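# Analyticity of the Supercritical Contact Process and Oriented Percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The dependence of the contact process and of oriented percolation on the infection parameter is considered. The survival probability and the upper invariant measure are shown to be real-analytic throughout the supercritical phase, in every dimension. In one space dimension, the same is shown for the edge speed. The proof continues the dynamics to complex parameters and shows that exponential convergence to equilibrium survives the continuation. The results answer the oriented version of a question of Kesten.

## I. Introduction

The contact process [11] and oriented percolation are the basic lattice models for the spread of an infection. They have a critical parameter $\lambda_c$, above which a single infected site has a positive probability $\theta(\lambda)$ of starting an infection that never dies out. Since the work of Bezuidenhout and Grimmett [1], their long-time behavior has been well understood for each fixed $\lambda>\lambda_c$. Surveys can be found in [5], [6], [15].

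Less is known about the dependence on $\lambda$. A singularity of $\theta$ above $\lambda_c$ would be a second phase transition, so it is natural to ask whether $\theta$ is analytic there. For unoriented percolation, this question goes back to Kesten [13]. It was answered on $\mathbb Z^d$ by Georgakopoulos and Panagiotis [10], and on nonamenable transitive graphs by Hermon and Hutchcroft [12]. Related results cover the Ising pressure [16], level sets of the Gaussian free field [17] and, recently, FK percolation and the Ising magnetization [2]. All of these concern unoriented models. For oriented percolation in the plane, $\theta$ is known to be infinitely differentiable above $\lambda_c$ [5], and contour expansions exist far from criticality (see, e.g., [3]). We know of no proof of analyticity on the whole supercritical phase, for either oriented model.

Orientation creates a specific difficulty. In unoriented percolation, a large finite cluster is enclosed by a connected surface of atypical blocks. Maximal connected sets of such blocks are disjoint and can be recognized locally, which permits the inclusion–exclusion argument of [10]. An oriented cluster grows inside a cone, and only the lid that stops it is atypical. The lid may consist of distant pieces. Whether they stop the cluster depends on the motion of fronts through typical regions.

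Our starting point is the method by which Tadić and Doucet [20] proved the analyticity of entropy rates of hidden Markov models. They continue the transition kernel to a complex kernel of total mass one, and pass to a time scale on which the real system forgets its initial condition. Exponential forgetting then outweighs the slow exponential growth of the total variation of the complex kernel. For a particle system this comparison fails as it stands: an error of order $e^{-ct}$ involves a space-time volume of order $t^{d+1}$. We restore it by an exact expansion into events that depend only on the surfaces of the regions where the infection is doomed. The interiors of these regions integrate to one, also for complex parameters.

Section II defines the models and states the main results. Sections III and IV apply them to the standard models. Sections V–VIII contain the proofs, and the Appendix collects three auxiliary facts.

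## II. Main Results

Let $d\ge1$, let $\mathcal N\subset\mathbb Z^d$ be finite and non-empty, and let $\|\cdot\|$ be the maximum norm. Elements of $\mathbb Z^d\times\mathbb T$ are called *points*. We treat two settings together.

*Continuous time.* Here $\mathbb T=\mathbb R$, $\lambda\in(0,\infty)$ and $0\notin\mathcal N$. Each site carries recovery marks at rate one. For $y-x\in\mathcal N$, arrows from $x$ to $y$ occur at rate $\lambda$. All these Poisson processes are independent. A *path* is the graph of a right-continuous function $g:[s,t]\to\mathbb Z^d$ with finitely many jumps, which jumps only along arrows and meets no recovery mark during $(s,t]$.

*Discrete time.* Here $\mathbb T=\mathbb Z$ and $\lambda\in(0,1)$. The bonds from $(x,t)$ to $(y,t+1)$, $y-x\in\mathcal N$, are open independently with probability $\lambda$. A *path* follows open bonds, and a *jump* is a change of site.

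Paths of duration zero are allowed. Arrows, recovery marks and bond states are all called *marks*, and $\mathbb P_\lambda$ is their law. We write $z\to z'$ if there is a path from $z$ to $z'$. For $B\subseteq\mathbb Z^d$ and $t\ge0$, let
$$\xi_t^B=\{y:(x,0)\to(y,t)\text{ for some }x\in B\}.$$
With $\xi_t^0=\xi_t^{\{0\}}$, the extinction time and the survival probability are
$$\tau=\inf\{t:\xi_t^0=\emptyset\},\qquad \theta(\lambda)=\mathbb P_\lambda(\tau=\infty).$$
The law of $\xi_t^{\mathbb Z^d}$ decreases to the *upper invariant measure* $\bar\nu_\lambda$. The reflection $(x,t)\mapsto(-x,-t)$, combined with reversal of all arrows or bonds, preserves $\mathbb P_\lambda$. In particular, $\mathbb P_\lambda(0\in\xi_t^{\mathbb Z^d})=\mathbb P_\lambda(\tau>t)$.

We call the model *planar* if $d=1$ and either $\mathcal N=\{-1,1\}$ in continuous time, or $\mathcal N=\{0,1\}$ in discrete time. In a planar model, two paths that exchange their order share a point. If moreover $\theta(\lambda)>0$, then $r_t=\max\xi_t^0$ satisfies $r_t/t\to\alpha(\lambda)$ almost surely on survival [4], [5]. The constant $\alpha(\lambda)$ is the *edge speed*.

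Fix a parameter $\lambda_0$, and let $V_\delta=\{\eta\in\mathbb C:|\eta-\lambda_0|<\delta\}$. We impose two conditions at $\lambda_0$ only, with a common constant $\kappa\ge1$.

**Assumption II.1.** $\theta(\lambda_0)>0$, and $\mathbb P_{\lambda_0}(t<\tau<\infty)\le\kappa e^{-t/\kappa}$ for $t\ge0$.

**Assumption II.2.** There is $v\in\mathbb R^d$ such that
$$\mathbb P_{\lambda_0}\big(\tau=\infty,\ x\in\xi_t^{\mathbb Z^d}\setminus\xi_t^0\big)\le\kappa e^{-t/\kappa}$$
for all integers $t\ge1$ and all $x\in\mathbb Z^d$ with $\|x-vt\|\le t/\kappa$.

Assumption II.1 says that extinction, when it occurs, occurs early. Assumption II.2 says that a surviving process forgets its initial condition inside a cone. It plays the part that filter stability plays in [20]. The assumptions enter the proof of Theorem II.1 only through Lemma V.1. For the standard models, both are known at every supercritical parameter.

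**Theorem II.1.** *Under Assumptions II.1 and II.2, there are $\delta,\gamma\in(0,1)$ and $C\ge1$ with the following property. Let $X\subset\mathbb Z^d$ be finite and non-empty, and let $f$ map the subsets of $X$ to $[-1,1]$. Then the functions*
$$F_t(\lambda)=\mathbb E_\lambda f(\xi_t^{\mathbb Z^d}\cap X),\qquad F_\infty(\lambda)=\int f(\xi\cap X)\,\bar\nu_\lambda(d\xi)$$
*have analytic continuations to $V_\delta$, which satisfy*
$$|F_t(\eta)|\le C^{|X|},\qquad |F_t(\eta)-F_\infty(\eta)|\le C^{|X|}\gamma^t$$
*for all $t\ge0$ and $\eta\in V_\delta$. In particular, $\theta(\lambda)$ and the moments $\mathbb E_\lambda(\tau^k;\tau<\infty)$, $k\ge1$, are real-analytic at $\lambda_0$.*

**Theorem II.2.** *Under Assumptions II.1 and II.2, the edge speed of a planar model is real-analytic at $\lambda_0$.*

Both theorems are proved in Section VII. The closest earlier results are those of [10] and [2]. From [10] we take the idea of using inclusion–exclusion to replace volumes by surfaces. The coarse-grained surface estimate is an oriented relative of an argument of Pete [18]. Our recursion is of Kirkwood–Salsburg type [19], and the proof of Theorem II.2 uses the break points of Kuczek [14]. The new ingredients are the factorization in Lemma VI.1, which relies on orientation, and the contours of Lemma VI.2.

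*Remark.* We do not address the regularity of the asymptotic shape for $d\ge2$.

## III. Example: The Contact Process

The nearest-neighbor contact process is the continuous-time model with $\mathcal N=\{x:\|x\|_1=1\}$. Let $\lambda_c=\inf\{\lambda:\theta(\lambda)>0\}$.

**Corollary III.1.** *For every $d\ge1$ and every $\lambda_0>\lambda_c$, the contact process satisfies the conclusions of Theorem II.1. For $d=1$, its edge speed is real-analytic on $(\lambda_c,\infty)$.*

Since $\theta$ vanishes below $\lambda_c$, the critical point is the only singularity of $\theta$ on $(0,\infty)$.

## IV. Example: Oriented Percolation

We consider two discrete-time models. The first has $\mathcal N=\{x:\|x\|_1\le1\}$, with $d\ge1$ arbitrary. The second has $d=1$ and $\mathcal N=\{0,1\}$. Up to a linear change of coordinates, the second is oriented bond percolation on the square lattice.

**Corollary IV.1.** *Both models satisfy the conclusions of Theorem II.1 at every $\lambda_0\in(\lambda_c,1)$. On the square lattice, the edge speed is real-analytic on $(\lambda_c,1)$.*

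The corollaries are proved in Section VIII.

## V. Results Related to Coarse Graining

In this section, we define blocks in which all long paths are joined to one another, and show that they are typical.

Put $D=d+1$ and $\rho=\max_{x\in\mathcal N}\|x\|$, and let $L>\rho$ be an integer. The *block* $b\in\mathbb Z^D$ is the set of points in $Lb+[0,L)^D$. When speaking of points, we identify a set of blocks with its union. An arrow or bond belongs to the block of its tail.

For a set $U$ of blocks, $U^{(r)}$ is the set of blocks within distance $r$ of $U$, and
$$\Delta U=U^{(2)}\setminus U.$$
We call $U$ *connected* if it is connected by steps of length one, and *linked* if it is connected by steps of length at most two, both in the maximum norm. A *box* is a product of $D$ finite integer intervals. Successive blocks visited by a path are at distance one.

In continuous time, the expected number of chains of $m$ successive arrows issuing from a given site during a given time interval of length $t$ is
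$$(\lambda|\mathcal N|t)^m/m!.\tag{1}$$
Fix an integer $M\ge\max\{2,2e^2\lambda_0|\mathcal N|\}$. At $\lambda_0$, the quantity (1) is at most $e^{-m}$ whenever $m\ge Mt/2$.

A path is *long* if it has duration at least $L$ or at least $ML$ jumps. Every extension of a long path is long. Put $R_0=\rho M+2$. A path with duration at most $L$ and at most $ML$ jumps stays within distance $R_0$ of the blocks of both its endpoints.

For an integer $T$, put $u=(\lfloor Tv\rfloor,T)\in\mathbb Z^D$ and $\mathcal E=\{u\}^{(R_0)}$. We fix $T$, independently of $L$, so large that
$$t-s\ge L,\qquad\|y-x-v(t-s)\|\le(t-s)/\kappa\tag{2}$$
for all points $(x,s)\in\{0\}^{(2R_0)}$ and $(y,t)\in\{u\}^{(2R_0)}$. This is possible because $t-s=TL+O(L)$ and $y-x=TLv+O(L)$, uniformly in $T$. Put $T'=T+R_0+1$.

A block $b$ is *good* if the following two conditions hold, and *bad* otherwise.

(G1) Each block of $\{b\}\cup(b+\mathcal E)$ contains a point which is both the start of a long path and the end of a long path.

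(G2) If $z\in b$ is the start of a long path and $z'\in b+\mathcal E$ is the end of a long path, then $z\to z'$ by a path with fewer than $MT'L$ jumps.

There is an integer $R\ge\|u\|+R_0+2$, independent of $L$, such that the goodness of $b$ is determined by the marks in $\{b\}^{(R)}$.

**Lemma V.1.** *Under Assumptions II.1 and II.2, the probability $\varepsilon_L=\mathbb P_{\lambda_0}(b\text{ is bad})$ tends to zero as $L\to\infty$.*

*Proof.* Take $b=0$. A given point is both the start and the end of paths of every duration with probability $\theta(\lambda_0)^2>0$. By ergodicity under spatial shifts, the bottom face of a given block contains such a point with probability tending to one. This gives (G1).

Let $W=\{0,u\}^{(2R_0)}$. It contains $O(L^D)$ points with integer time. By union bounds, each of the following statements holds with probability tending to one.

(a) No path starting in $W$ makes $ML$ jumps within duration $L$. No path starting in block $0$ makes $MT'L$ jumps within duration $T'L$.

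(b) Every integer-time point of $W$ that starts a path of duration $L-1$ starts paths of every duration. The same holds with "ends" in place of "starts".

(c) Let $z_1\in\{0\}^{(2R_0)}$ and $z_1'\in\{u\}^{(2R_0)}$ have integer times. If $z_1$ starts, and $z_1'$ ends, paths of every duration, then $z_1\to z_1'$.

Indeed, (a) follows from (1), and is automatic in discrete time. Statement (b) follows from Assumption II.1 and reflection. Statement (c) follows from Assumption II.2 and (2).

Suppose (a)–(c) hold, and let $z,z'$ be as in (G2). By (a), $z$ starts a path of duration $L$ with fewer than $ML$ jumps, and $z'$ ends such a path. Let $z_1$ be the first integer-time point of the former, and $z_1'$ the last integer-time point of the latter. Then $z\to z_1\to z_1'\to z'$ by (b) and (c). By (a), this path has fewer than $MT'L$ jumps. ∎

## VI. Results Related to the Contour Expansion

In this section, the indicator of survival is written as a signed sum of events that depend on few blocks. Until the last estimate, all arguments are deterministic and apply to every locally finite configuration of marks.

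Fix a *horizon* $h\in L\mathbb Z$. A point is *viable* if it starts a path which is long or which ends at a time $\ge h$. Viability of a point of $b$ is determined by the marks in $\{b\}^{(R_0)}$. We repeatedly use the following property:
$$\text{if }z\to z'\text{ and }z'\text{ is viable, then }z\text{ is viable.}\tag{3}$$

A *domain* is a finite set $\Lambda$ of blocks lying before time $h$. Define
$$\mathcal C_\Lambda=\{z: z\to z'\text{ for some viable }z'\notin\Lambda\}.$$
This set consists of viable points, contains all viable points outside $\Lambda$, and decreases as $\Lambda$ grows.

A block of $\Lambda$ is *dead* if it does not meet $\mathcal C_\Lambda$. It is *deficient* if it is dead or contains a viable point outside $\mathcal C_\Lambda$. The sets of dead and deficient blocks are denoted by $\mathcal Z(\Lambda)\subseteq\mathcal U(\Lambda)\subseteq\Lambda$. Every viable point outside $\mathcal U(\Lambda)$ belongs to $\mathcal C_\Lambda$.

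**Lemma VI.1.** *Let $\Lambda$ be a domain, let $U\subseteq\Lambda$ be non-empty and linked, and put $\Lambda'=\Lambda\cap U^{(1)}$. Then $U$ is a maximal linked subset of $\mathcal U(\Lambda)$ if and only if*
$$\mathcal U(\Lambda')=U,\qquad\mathcal U(\Lambda\setminus U)\cap\Delta U=\emptyset.\tag{4}$$
*In that case, $\mathcal C_\Lambda$ agrees with $\mathcal C_{\Lambda'}$ on $U^{(1)}$, and with $\mathcal C_{\Lambda\setminus U}$ outside $U$.*

*Proof.* Write $\Delta_1=U^{(1)}\setminus U$ and $\Delta_2=U^{(2)}\setminus U^{(1)}$. A path leaving $U^{(1)}$ visits $\Delta_2$, and a path entering $U$ visits $\Delta_1$. Together with (3), this gives two facts.

(a) A point of $\mathcal C_{\Lambda'}\cap U^{(1)}$ belongs to $\mathcal C_\Lambda$ or has a path to a viable point of $\Delta_2$.

(b) A point of $\mathcal C_{\Lambda\setminus U}\setminus U$ belongs to $\mathcal C_\Lambda$ or has a path to a viable point of $\Delta_1$.

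Hence the two agreements asserted in the lemma hold as soon as
$$\text{every viable point of }\Delta U\text{ belongs to }\mathcal C_\Lambda.\tag{5}$$
They imply in turn that
$$\mathcal U(\Lambda')=\mathcal U(\Lambda)\cap U^{(1)},\qquad\mathcal U(\Lambda\setminus U)=\mathcal U(\Lambda)\setminus U.\tag{6}$$
If $U$ is a maximal linked subset of $\mathcal U(\Lambda)$, then (5) holds, and (6) gives (4).

Conversely, assume (4). Viable points of $\Delta_1$ then belong to $\mathcal C_{\Lambda'}$, and viable points of $\Delta_2$ belong to $\mathcal C_{\Lambda\setminus U}$. Suppose that a viable point of $\Delta U$ lies outside $\mathcal C_\Lambda$. Then so does every point it leads to. Applying (a) and (b) alternately, we obtain an infinite sequence $z_1\to z_2\to\cdots$ which alternates between $\Delta_1$ and $\Delta_2$.

Each of these paths leaves a block of $\Delta U$. It does so either at a time in $L\mathbb Z$ or along an arrow or bond, and different paths do so at different times. Since $\Delta U$ is bounded, only finitely many such times exist. This contradiction proves (5). Now (4) and (6) give $\mathcal U(\Lambda)\cap U^{(2)}=U$, as required. ∎

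For $\Lambda,U,\Lambda'$ as above and $Z\subseteq U$, define
$$E(\Lambda,U,Z)=\{\mathcal U(\Lambda')=U,\ \mathcal Z(\Lambda')=Z\},\qquad\Gamma=U^{(2)}\setminus Z.$$
We call $\Gamma=\Delta U\cup(U\setminus Z)$ the *contour* of $(U,Z)$. The *hull* of a finite connected set of blocks is its union with the finite connected components of its complement.

**Lemma VI.2.** *The event $E=E(\Lambda,U,Z)$ has the following properties.*

*(i) It is determined by the marks in $\Gamma^{(R)}$. On $E$, these marks also determine $\mathcal C_{\Lambda'}\cap U$.*

*(ii) On $E$, the set $U\cap\Gamma^{(R)}$ contains at least $5^{-D-1}|\Gamma|$ bad blocks.*

*(iii) Suppose $E\ne\emptyset$, and let $H$ be the hull of a connected component of $\Gamma$. Then either $U\subseteq H$, or both $H^{(1)}\setminus H\subseteq Z$ and $H\not\subseteq\Lambda$.*

*Proof.* (i) By (3), a path from $\Lambda'$ to a viable point outside $\Lambda'$ may be stopped at its first exit from $\Lambda'$. It then lies in $U^{(2)}$. If it visits $Z$, its portion starting in the last block of $Z$ it visits lies in $\Gamma^{(1)}$.

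Thus $\mathcal C_{\Lambda'}$ avoids $Z$ if and only if no path inside $\Gamma^{(1)}$ leads from $Z$ to a viable point outside $\Lambda'$. This condition is determined by the marks in $\Gamma^{(R)}$. When it holds, all blocks of $Z$ are dead, and all stopped paths lie in $\Gamma$. The same marks then determine $\mathcal C_{\Lambda'}\cap\Lambda'$ and the status of each block of $\Lambda'\setminus Z\subseteq\Gamma$.

(ii) We first show that a block $b\in U$ is bad in each of the following cases:

(a) $b+\mathcal E$ contains a point of $\mathcal C_{\Lambda'}$ which is the end of a long path;

(b) $b+\mathcal E\not\subseteq U$.

Suppose that $b$ is good. By (G1), case (b) reduces to case (a). In case (a), (G2) shows that every start of a long path in $b$ belongs to $\mathcal C_{\Lambda'}$, and (G1) shows that there is one. Every other viable point of $b$ reaches time $h$, so it belongs to $\mathcal C_{\Lambda'}$ too. Hence $b$ is not deficient, a contradiction.

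Let $m$ be the number of bad blocks in $U\cap\Gamma^{(R)}$. If $b\in U$, $e\in\mathcal E$ and $b+e\notin U$, then $b$ is bad and lies within distance $\|e\|\le R$ of $\Delta U$. As $U$ is finite,
$$|U\setminus(U+e)|=|(U+e)\setminus U|\le m\qquad(e\in\mathcal E).\tag{7}$$
For $\|w\|\le2$, both $u$ and $u+w$ belong to $\mathcal E$. Therefore
$$|U\triangle(U+w)|=|(U+u)\triangle(U+u+w)|\le4m,$$
and so $|\Delta U|\le4\cdot5^Dm$.

Next, let $w\in U\setminus Z$ satisfy $w-u\in U$. There is a path from a point of $w$ to a viable point outside $\Lambda'$, and it lies in $\mathcal C_{\Lambda'}$. If it is not long, then case (b) applies to $w-u$. If it is long, its shortest long initial segment shows that case (a) applies to $w-u$. So there are at most $m$ such blocks $w$. By (7), at most $m$ further blocks $w\in U$ have $w-u\notin U$. Altogether,
$$|\Gamma|\le(4\cdot5^D+2)m\le5^{D+1}m.$$

(iii) By Lemma A2, the set $H^{(1)}\setminus H$ is connected. Its blocks are adjacent to the given component of $\Gamma$, so they do not belong to $\Gamma$. The set $Z$ is not adjacent to the complement of $U^{(2)}$. Hence $H^{(1)}\setminus H$ is either disjoint from $U^{(2)}$ or contained in $Z$. In the first case, the connected set $U^{(2)}$ meets $H$ and therefore lies in $H$.

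In the second case, suppose that $H\subseteq\Lambda$, and take a configuration in $E$. Let $H_*$ consist of the blocks of the non-empty set $H\setminus Z$ with the largest time coordinate. The block directly above any block of $H_*$ belongs to $Z$. Thus $H_*\subseteq\Lambda'\setminus Z$. Consequently, there is a path from $H_*$ to a viable point outside $\Lambda'$. It avoids $Z$, so it stays in $H\setminus Z$. Time does not decrease along it, so it stays in $H_*\subseteq\Lambda'$. This is a contradiction. ∎

We now construct the expansion. A *test* is a point or a block. A point test *fails for* $\Lambda$ if the point is viable and lies outside $\mathcal C_\Lambda$. A block test fails if the block belongs to $\mathcal U(\Lambda)$. In either case, a failing test is located in a deficient block.

For a finite list $\mathcal R$ of tests, let $G(\Lambda,\mathcal R)$ be the indicator that none of them fails for $\Lambda$. Let $a$ be the first test of $\mathcal R$, and let $\mathcal R'$ be the rest of the list. Then $G(\Lambda,\mathcal R')-G(\Lambda,\mathcal R)$ is the indicator that $a$ fails and no test of $\mathcal R'$ does. Decompose this event according to the maximal linked subset of $\mathcal U(\Lambda)$ in which $a$ is located. Lemma VI.1 gives
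$$G(\Lambda,\mathcal R)=G(\Lambda,\mathcal R')-\sum_{U,Z}\mathbf 1_{E'(U,Z)}\,G\big(\Lambda\setminus U,(\mathcal R',\Delta U)\big).\tag{8}$$
The sum runs over linked sets $U\subseteq\Lambda$ containing the block of $a$, and over $Z\subseteq U$. The blocks of $\Delta U$ are appended to the list in lexicographic order. The event $E'(U,Z)$ requires that $E(\Lambda,U,Z)$ occurs, that $a$ fails for $\Lambda'$, and that no test of $\mathcal R'$ located in $U$ fails for $\Lambda'$. Here we used that tests located in $U$ never fail for $\Lambda\setminus U$.

Let $S$ be a finite non-empty set of points with times at most $h$, and let $A$ be the set of their blocks. Let $\Lambda_0$ be a domain which is a box. We iterate (8), starting from $G(\Lambda_0,S)$, until the list is empty. The iteration terminates, since each step either shrinks the domain or keeps it and shortens the list.

A *history* $\pi$ records the term chosen at each step. Let $(U_1,Z_1),\dots,(U_k,Z_k)$ be the pairs chosen in $\pi$, and let $\Gamma_1,\dots,\Gamma_k$ be their contours. The sets $U_i$ are disjoint. The *size* of $\pi$ is $\sum_i|\Gamma_i|$. Let $E_\pi$ be the intersection of the corresponding events $E'(U_i,Z_i)$ with the event that all points of $S$ are viable. Then
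$$\mathbf 1\{S\subseteq\mathcal C_{\Lambda_0}\}=\sum_\pi(-1)^{k(\pi)}\mathbf 1_{E_\pi}.\tag{9}$$
We call $\pi$ *admissible* if $E_\pi\ne\emptyset$.

**Lemma VI.3.** *There is $C_1\ge1$, depending only on $d$, such that the following statements hold for all $n\ge0$.*

*(i) At most $C_1^{n+|S|}$ admissible histories have size $n$. For each of them, all sets $U_i^{(2)}$ lie in $A^{(|S|+3n)}$.*

*(ii) If $\pi$ has size $n$, then $E_\pi$ is determined by the marks in at most $(2R+1)^D(n+|S|)$ blocks.*

*(iii) Under Assumptions II.1 and II.2, $L$ can be chosen independently of $n,S,h,\Lambda_0$ so that $\mathbb P_{\lambda_0}(E_\pi)\le(4C_1)^{-2n}$ for every $\pi$ of size $n$.*

*Proof.* (i) Let $\pi$ be admissible, and let $\Gamma'$ be a connected component of $\Gamma_i$, with hull $H$. We claim that $H^{(1)}$ meets $A\cup\bigcup_{j<i}\Gamma_j$. Apply Lemma VI.2(iii) with $\Lambda=\Lambda_0\setminus\bigcup_{j<i}U_j$.

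In the first alternative, $H$ contains the block of the test at which $U_i$ was chosen. This block belongs to $A$ or to some $\Delta U_j$ with $j<i$.

In the second alternative, $H^{(1)}\setminus H\subseteq Z_i\subseteq\Lambda_0$. As $\Lambda_0$ is a box, $H\subseteq\Lambda_0$. Hence $H$ meets some $U_j$ with $j<i$. The connected set $H^{(1)}$ also meets $Z_i$, which is disjoint from $U_j$. So it meets $\Delta U_j\subseteq\Gamma_j$. This proves the claim.

The hull $H$ lies in the smallest box containing $\Gamma'$. We can therefore join $\Gamma'$ to $A\cup\bigcup_{j<i}\Gamma_j$ by adding at most $|\Gamma'|$ blocks. Doing this for all components produces a set $\mathcal A\supseteq A\cup\bigcup_i\Gamma_i$ of at most $m=|S|+2n$ blocks, each of whose connected components meets $A$. Exploring $\mathcal A$ from $A$ examines at most $3^Dm$ blocks. Hence there are at most $2^{3^Dm}$ possibilities for $\mathcal A$.

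Give each block $b\in\mathcal A^{(2)}$ a label of $5^D+1$ bits. If $b\in U_i$, the label states whether $b\in Z_i$, and which blocks of $\{b\}^{(2)}$ belong to $U_i$. This is unambiguous because the $U_i$ are disjoint. All other blocks of $\mathcal A^{(2)}$ receive the zero label. A block $b\in U_i\setminus\mathcal A^{(2)}$ automatically satisfies $b\in Z_i$ and $\{b\}^{(2)}\subseteq U_i$. Since $U_i$ is linked, the pair $(U_i,Z_i)$ can be recovered from $\mathcal A$, the labels, and any one block of $U_i$.

Each step of the iteration removes one test, so $\pi$ has at most $|S|+\sum_i|\Delta U_i|\le m$ steps. Record one bit per step, stating whether a pair was chosen. These data determine $\pi$, because the current test supplies a block of the chosen set. This proves the bound on the number of histories.

Finally, suppose that $b\in U_i$ is at distance greater than $n$ from $\Gamma_i$. Then $\{b\}^{(n)}\subseteq U_i$. Each of the $(2n+1)^d>n$ lines through this cube in the time direction meets $\Delta U_i$, which contradicts $|\Gamma_i|\le n$. Thus $U_i^{(2)}\subseteq\Gamma_i^{(n)}\subseteq A^{(|S|+3n)}$.

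(ii) By Lemma VI.2(i), $E_\pi$ is determined by the marks in $(A\cup\bigcup_i\Gamma_i)^{(R)}$.

(iii) The deterministic set $\bigcup_i\Gamma_i^{(R)}$ has at most $(2R+1)^Dn$ blocks. On $E_\pi$, at least $5^{-D-1}n$ of them are bad, by Lemma VI.2(ii) and the disjointness of the $U_i$. Among these we can select at least $\beta n$ blocks at mutual distances greater than $2R$, where $\beta=5^{-D-1}(4R+1)^{-D}$. Blocks so far apart are bad independently. A union bound gives
$$\mathbb P_{\lambda_0}(E_\pi)\le\big(2^{(2R+1)^D}\varepsilon_L^{\beta}\big)^n.$$
Neither $R$ nor $C_1$ depends on $L$, so Lemma V.1 completes the proof. ∎

## VII. Proof of Main Results

From now on, Assumptions II.1 and II.2 are in force, and $L$ is fixed as in Lemma VI.3(iii). Both theorems follow from the next lemma. We write $S\Rightarrow h$ for the event that every point of $S$ has a path to time $h$.

**Lemma VII.1.** *There are $\delta\in(0,1)$ and $C_2\ge1$ such that the following statements hold for all $S$, $A$ and $h$ as in Section VI.*

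*(i) Let $B$ be an event determined by the marks in $s$ blocks. Then $\mathbb P_\lambda(B\cap\{S\Rightarrow h\})$ has an analytic continuation to $V_\delta$, bounded in modulus by $C_2^{|S|+s}$.*

*(ii) Let $h'\in L\mathbb Z$ with $h'\ge h$, and suppose that $A^{(\ell)}$ lies before time $h$. Then the continuations of $\mathbb P_\lambda(S\Rightarrow h)$ and $\mathbb P_\lambda(S\Rightarrow h')$ differ by at most $C_2^{|S|}2^{-\ell/3}$ on $V_\delta$.*

*Proof.* (i) By Lemma A1 and Lemma VI.3(ii), (iii), we can choose $\delta$ so that
$$|\mathbb P_\eta(B\cap E_\pi)|\le(4C_1)^{-n}\,2^{n+|S|+s}$$
for all $\eta\in V_\delta$ and all $\pi$ of size $n$. We also take $\delta$ so small that the real points of $V_\delta$ are valid parameters. By Lemma VI.3(i),
$$\sum_{\pi\text{ of size }n}|\mathbb P_\eta(B\cap E_\pi)|\le(2C_1)^{|S|}\,2^{s-n}.\tag{10}$$
By (9), the function $\mathbb P_\lambda(B\cap\{S\subseteq\mathcal C_{\Lambda_0}\})$ therefore has an analytic continuation bounded by $2^{s+1}(2C_1)^{|S|}$ on $V_\delta$.

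Let $\Lambda_0$ increase to the set of all blocks before time $h$. A point that reaches time $h$ belongs to every $\mathcal C_{\Lambda_0}$. If a given point does not reach time $h$, then the set of points it leads to is almost surely bounded, by (1). Such a point lies outside $\mathcal C_{\Lambda_0}$ for large $\Lambda_0$. So the functions above converge to $\mathbb P_\lambda(B\cap\{S\Rightarrow h\})$ for all real $\lambda\in V_\delta$. By Vitali's theorem, they converge on $V_\delta$ to an analytic function with the same bound.

(ii) Compare the expansions (9) for $h$ and $h'$, with boxes containing $A^{(\ell)}$. At points more than $L$ time units before $h$, the two notions of viability coincide. By Lemma VI.3(i), the admissible histories with $|S|+3n+R\le\ell$ are thus the same in both expansions, and have the same events. By (10), the remaining terms contribute at most
$$4(2C_1)^{|S|}\,2^{-(\ell-R-|S|)/3}.$$
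Letting the boxes increase and enlarging $C_2$ gives (ii). ∎

**Proof of Theorem II.1.** For non-empty $X'\subseteq X$, put
$$\Phi_t(\lambda)=\mathbb P_\lambda(X'\subseteq\xi_t^{\mathbb Z^d}),\qquad S=\{(-x,-t):x\in X'\}.$$
By reflection and stationarity, $\Phi_{t+jL}(\lambda)=\mathbb P_\lambda(S\Rightarrow jL)$ for integers $j\ge0$. Lemma VII.1(i) shows that $\Phi_t$ is analytic and bounded by $C_2^{|X'|}$ on $V_\delta$. For $t\ge L$, part (ii) with $\ell=\lfloor t/L\rfloor-1$ gives
$$|\Phi_{t+jL}(\eta)-\Phi_t(\eta)|\le2C_2^{|X'|}\,2^{-t/(3L)}.$$
Hence $\Phi_{t+jL}$ converges uniformly on $V_\delta$ as $j\to\infty$. The limit is analytic, equals $\bar\nu_\lambda(X'\subseteq\xi)$ for real $\lambda$, and differs from $\Phi_t$ by at most the same bound.

By Möbius inversion, $f(\xi\cap X)=\sum_{X'\subseteq X}c_{X'}\mathbf 1\{X'\subseteq\xi\}$ with $\sum|c_{X'}|\le3^{|X|}$. This proves both estimates, with $\gamma=2^{-1/(3L)}$ and a suitable $C$.

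For $X=\{0\}$ and $f(\xi)=\mathbf 1\{0\in\xi\}$, we have $F_\infty=\theta$ and $F_t-F_\infty=\mathbb P_\lambda(t<\tau<\infty)$. The moment $\mathbb E_\lambda(\tau^k;\tau<\infty)$ is the integral, or sum, of this difference against a polynomial in $t$. It converges uniformly on $V_\delta$, and is therefore analytic. ∎

**Proof of Theorem II.2.** In this proof, $c$ and $C$ denote positive constants which may change from line to line. They are uniform over real $\lambda$ near $\lambda_0$. For such $\lambda$, Theorem II.1 and (1) give
$$\theta\ge c,\qquad0\le\theta_n-\theta\le Ce^{-cn},\qquad\mathbb E_\lambda(r_n^2;\tau>n)\le C(n+1)^2,\tag{11}$$
where $\theta_n=\mathbb P_\lambda(\tau>n)$. Put $m_n=\mathbb E_\lambda(r_n;\tau>n)$. We first show that
$$|m_{n+1}-m_n-\alpha\theta|\le Ce^{-cn}.\tag{12}$$

Let $\bar{\mathbb P}$ be $\mathbb P_\lambda$ conditioned on survival. Following [14], call an integer $k\ge0$ a *break time* if $\tau>k$ and the process started from $(r_k,k)$ survives. By the Markov property, $k$ is a break time with $\bar{\mathbb P}$-probability $\theta_k$. By planarity, after a break time $k$ the right edge is that of the process started from $(r_k,k)$. Given that $k$ is a break time, this process has law $\bar{\mathbb P}$, up to a shift.

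Let $\sigma$ be the first positive break time. To bound it, put $k_1=1$ and $k_{i+1}=k_i+\lceil\tau_i\rceil$, where $\tau_i$ is the lifetime of the process started from $(r_{k_i},k_i)$. Stop when $\tau_i=\infty$ or $\xi^0_{k_i}=\emptyset$. Given the past, each $\tau_i$ has the law of $\tau$. By (11), the quantity $q=\mathbb E_\lambda(e^{c\lceil\tau\rceil};\tau<\infty)$ is uniformly smaller than one for small $c$. Thus
$$\mathbb E_\lambda(e^{c\sigma};\tau=\infty)\le e^c/(1-q).$$

By the Cauchy–Schwarz inequality, $g_j=\bar{\mathbb E}(r_{j+1}-r_j;\sigma>j)$ satisfies $|g_j|\le Ce^{-cj}$. Decomposing according to the last break time in $\{0,\dots,n\}$ gives
$$\bar{\mathbb E}(r_{n+1}-r_n)=\sum_{j=0}^n\theta_{n-j}\,g_j.$$
The right side converges at a uniform exponential rate. Its limit is $\alpha$, because $r_n/n\to\alpha$ in $L^1(\bar{\mathbb P})$ by (11). Also by (11), $|m_n-\theta\,\bar{\mathbb E}r_n|\le Ce^{-cn}$. This proves (12).

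Next, we approximate $m_n$ by a function to which Lemma VII.1 applies. On $\{\tau>n\}$, put $y_0=0$. For $j<n$, let $y_{j+1}$ be the largest $y$ such that $(y_j,j)\to(y,j+1)$ and $(y,j+1)$ reaches time $n$. By planarity and induction, $(y_j,j)\to(r_n,n)$ for all $j$. In particular, $y_n=r_n$.

Let $W_j(x)$ be the largest distance from $x$ attained up to time $j+1$ by a path from $(x,j)$. In both settings, $\mathbb P_\lambda(W_j(x)=w)\le(2\lambda)^w/w!$. Variables with different $j$ are independent.

Call integer sequences $(x_j)_{j\le n}$, $(w_j)_{j<n}$ an *itinerary* if $x_0=0$ and $|x_{j+1}-x_j|\le w_j$ for all $j<n$. Summing over itineraries, we find that the event $\{\tau>n,\ \sum_jW_j(y_j)>Nn\}$ has probability at most
$$e^{-Nn}\Big(\sum_{w\ge0}(2w+1)\frac{(2e\lambda)^w}{w!}\Big)^n\le e^{-n}$$
for a large constant $N$. Consequently,
$$\tilde m_n=\mathbb E_\lambda\Big(r_n;\ \tau>n,\ \sum_{j<n}W_j(y_j)\le Nn\Big)$$
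satisfies $|\tilde m_n-m_n|\le Ce^{-cn}$.

There are at most $e^{Nn}\big(\sum_w(2w+1)e^{-w}\big)^n\le C^n$ itineraries with $\sum_jw_j\le Nn$. Fix one, and consider the event
$$\{\tau>n\}\cap\bigcap_{j<n}\{y_{j+1}=x_{j+1},\ W_j(x_j)=w_j\}.$$
It is determined by two pieces of information. The first is the marks in the rectangles $[x_j-w_j-1,x_j+w_j+1]\times[j,j+1]$. The second is the set of those points $(y,j+1)$, $|y-x_j|\le w_j$, that reach time $n$.

The rectangles meet at most $Cn$ blocks, and at most $(2N+1)n$ points are involved. By inclusion–exclusion, the indicator of the event is a signed sum of at most $3^{(2N+1)n}$ indicators of events $B\cap\{S\Rightarrow n\}$. In each of them, $1\le|S|\le Cn$ and $B$ depends on at most $Cn$ blocks. After a time shift taking $n$ to $0$, Lemma VII.1(i) applies. Hence $\tilde m_n$ has an analytic continuation to $V_\delta$ bounded by $C^n$.

By (12), the functions $\tilde m_{n+1}-\tilde m_n$ converge exponentially to $\alpha\theta$ on a real neighborhood of $\lambda_0$. Lemma A3 shows that $\alpha\theta$ is real-analytic at $\lambda_0$. Since $\theta$ is analytic and positive there, $\alpha$ is analytic too. ∎

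## VIII. Proof of Corollaries III.1 and IV.1

It remains to verify Assumptions II.1 and II.2, which we do from published estimates.

Consider the contact process, or the discrete-time model with $\mathcal N=\{x:\|x\|_1\le1\}$. For every $\lambda>\lambda_c$ there are $c,C>0$ such that, for all $t\ge0$,
$$\mathbb P_\lambda(t<\tau<\infty)\le Ce^{-ct},\tag{13}$$
$$\mathbb P_\lambda\big(\tau=\infty,\ \xi_t^0\cap[-ct,ct]^d\ne\xi_t^{\mathbb Z^d}\cap[-ct,ct]^d\big)\le Ce^{-ct}.\tag{14}$$
These estimates originate in [7], and extend to the whole supercritical phase by the construction of [1]; see [6]. For the contact process, (13) is contained in [15, Theorem I.2.30], and (14) in the large deviation bound for the coupled region in [9]. For oriented percolation, see [8, Section 2]. They give both assumptions, with $v=0$.

For the square lattice and $\lambda>\lambda_c$, the following facts are proved in [5], in the coordinate $2x-t$. Estimate (13) holds, $\alpha(\lambda)>1/2$, and $\mathbb P_\lambda(\tau>t,\ r_t\le at)$ decays exponentially for every $a<\alpha(\lambda)$. The symmetry $x\mapsto t-x$ gives the corresponding bound for the left edge. By planarity, $\xi_t^0$ and $\xi_t^{\mathbb Z}$ agree between the two edges. Taking $a\in(1/2,\alpha(\lambda))$, we obtain Assumption II.2 with $v=1/2$.

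The corollaries now follow from Theorems II.1 and II.2. ∎

## Appendix

The three facts below are standard. The first bounds the total variation of the complex law of the marks, as in [13], [20].

**Lemma A1.** *Let $B$ be determined by the marks in $m$ blocks. Then $\mathbb P_\lambda(B)$ extends to an entire function $\mathbb P_\eta(B)$, and*
$$|\mathbb P_\eta(B)|\le\mathbb P_{\lambda_0}(B)^{1/2}\exp\big(c\,mL^D|\eta-\lambda_0|^2\big),$$
*where $c$ depends only on $\lambda_0$ and $\mathcal N$.*

*Proof.* Put $V=mL^D|\mathcal N|$, and let $J$ be the number of arrows, or open bonds, in these blocks. Define $\mathbb P_\eta(B)=\mathbb E_{\lambda_0}(\mathbf 1_BQ_\eta)$, where
$$Q_\eta=\Big(\frac{\eta}{\lambda_0}\Big)^Je^{-(\eta-\lambda_0)V}\quad\text{or}\quad Q_\eta=\Big(\frac{\eta}{\lambda_0}\Big)^J\Big(\frac{1-\eta}{1-\lambda_0}\Big)^{V-J}$$
in continuous or discrete time, respectively. This function is entire, and it has the required values at real parameters. A direct computation shows that $\mathbb E_{\lambda_0}|Q_\eta|^2$ equals
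$$\exp\Big(\frac{V|\eta-\lambda_0|^2}{\lambda_0}\Big)\quad\text{or}\quad\Big(1+\frac{|\eta-\lambda_0|^2}{\lambda_0(1-\lambda_0)}\Big)^V,$$
respectively. The Cauchy–Schwarz inequality gives the bound. ∎

**Lemma A2** (cf. [21]). *If $H$ is the hull of a finite non-empty connected subset of $\mathbb Z^D$, $D\ge2$, then $H^{(1)}\setminus H$ is connected.*

*Proof.* Both $H$ and its complement are connected. Replace each element of $\mathbb Z^D$ by the closed unit cube centered at it. We obtain two closed connected sets covering $\mathbb R^D$. Their intersection is connected, since $\mathbb R^D$ is unicoherent. The cubes of $H^{(1)}\setminus H$ cover this intersection, and each of them meets it. So their union is connected. ∎

**Lemma A3.** *Let $\phi_n$, $n\ge1$, be analytic on $V_\delta$, with $|\phi_n|\le C^n$. Suppose that $|\phi_n-\phi|\le C\gamma^n$ on $V_\delta\cap\mathbb R$, where $\gamma\in(0,1)$. Then $\phi$ is real-analytic at $\lambda_0$.*

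*Proof.* Apply the two-constants theorem in the upper and lower halves of $V_{\delta/2}$. It gives
$$|\phi_{n+1}(\eta)-\phi_n(\eta)|\le(2C\gamma^n)^{\omega(\eta)}(2C^{n+1})^{1-\omega(\eta)},$$
where $\omega(\eta)$ is the harmonic measure of the diameter. As $\omega(\eta)\to1$ when $\eta\to\lambda_0$, the sequence $\phi_n$ converges uniformly on a complex neighborhood of $\lambda_0$. ∎
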